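\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\PP{{\mathbb P}}\def\KK{{\mathbb K}}
\def\T{{\bf T}}\def\OO{{\mathcal O}}\def\NN{{\mathcal N}}\def\cS{{\mathcal S}}\def\XX{{\mathfrak X}}
\def\Ell{\mathcal E\ell\ell}\def\one{{\bf 1}}\def\la{\langle}\def\ra{\rangle}\def\om{\omega}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\HQ}{HQ}

\title{Quantum elliptic classes of Schubert varieties via Bethe ansatz}
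\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Giambelli formula for quantum elliptic Schubert calculus. Let $X$ be a flag variety of type A whose steps have equal size, for example the full flag variety or $Gr(r,2r)$. The Borisov-Libgober classes of the spaces of stable maps, with twisted boundary, define an associative deformation of the cohomology ring of $X$. We show that its spectrum is given by the nested elliptic Bethe equations, and that the quantum class of every Schubert variety is the elliptic weight function evaluated at the Bethe roots, without correction terms. As a byproduct all structure constants are explicit residues of theta functions. The proof connects the space of stable maps with the hyperquot scheme by crepant birational maps which respect the Schubert conditions.
\end{abstract}

\maketitle

\section{Introduction}

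Rim\'anyi and Weber \cite{RW} attached an elliptic class to every Schubert variety. Their class depends on a dynamical parameter $\lambda$, and in type A it is represented by the elliptic weight function of \cite{RTV}. That statement only concerns the values of the weight function at the finitely many torus fixed points. In representation theory weight functions are evaluated elsewhere, namely at the solutions of the Bethe equations. In this paper we show that these values are Schubert classes too. They are the eigenvalues of multiplication by elliptic Schubert classes in a ring built from the elliptic genera of the spaces of rational curves.

\subsection{Background}
A quantum Giambelli formula expresses the Schubert basis of a quantum ring as functions on its spectrum. The first one is due to Bertram \cite{Be}, for the quantum cohomology of Grassmannians. Nekrasov and Shatashvili \cite{NS} predicted that such spectra are given by Bethe equations, which are rational, trigonometric or elliptic according to the cohomology theory. The rational and trigonometric cases are treated in \cite{GRTV, GK, KPSZ, HK2}. The role of trigonometric weight functions in quasimap counts was found in \cite{AO}.

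Gromov-Witten invariants with values in cobordism were studied in \cite{CG, HK1}, and a framework for generalized quantum products is given in \cite{QGC}. Elliptic ring relations were proposed on physical grounds in \cite{CSZ}, which reports on forthcoming work of Bouaziz, Huq-Kuruvilla and Lee. We know of no published quantum Giambelli formula at the elliptic level.

\subsection{The quantum elliptic class $\hat s_\om(\lambda)$}
Let $N=nr$, and let $X$ be the variety of flags
$$\cS_1\subset\dots\subset\cS_n=\C^N,\qquad \dim\cS_k=kr,$$
with the action of $\T=(\C^*)^N$. We identify $H_2(X;\Z)$ with the root lattice of $\mathfrak{gl}_n$. Let $E(X_\om,\lambda)$ be the elliptic class of the Schubert variety $X_\om$, and put
$$s_\om(\lambda)=E(X_\om,\lambda)/\Ell(X).$$

The space of stable maps to $X$ has a boundary divisor for each degree $\gamma$ of a bubble. In order to form its elliptic class we must assign log discrepancies to these divisors. If the bubble carries a marked point at which $s_\om(\lambda)$ is inserted, we take
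\begin{equation}\label{phi}
\varphi_\lambda(\gamma)=\tfrac12(\gamma,\gamma)+(\lambda,\gamma).
\end{equation}
If it carries no marked point, we take $\varphi_{r\rho}(\gamma)-1$. Thus the dynamical parameter twists the boundary of the moduli space as well as the boundary of $X_\om$. Integration gives the invariants
$$\la s_{\om_1}(\lambda_1),\dots,s_{\om_m}(\lambda_m)\ra_d .$$
In Section \ref{sec:ring} we organize them into a commutative ring $(H^*_\T(X)[[Q]],*)$ with distinguished elements $\hat s_\om(\lambda)$. At $Q=0$ we recover the cup product and the classes $s_\om(\lambda)$.

\subsection{Relation to weight functions}
Let $t^{(k)}_a$ be variables, where $1\le k<n$ and $1\le a\le kr$, and let $t^{(n)}_a=z_a$ be the equivariant variables. The elliptic Bethe equations are $Y_{k,a}=1$, where
\begin{equation}\label{bethe}
Y_{k,a}=Q_k\,\frac{\prod_c\delta(t^{(k+1)}_c-t^{(k)}_a,h)}{\prod_c\delta(t^{(k)}_a-t^{(k-1)}_c,h)}
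\prod_{b\ne a}\frac{\theta(t^{(k)}_a-t^{(k)}_b+h)}{\theta(t^{(k)}_a-t^{(k)}_b-h)} .
\end{equation}
For $n=2$ these are the equations of \cite{FV}. Let $\KK$ be the fraction field of $\C[[z_1,\dots,z_N]]$. Each fixed point $\sigma\in X^\T$ deforms to a unique solution $t_\sigma$ over $\KK[[Q]]$. Let $f_\om(t,\lambda)$ be the elliptic weight function, normalized as in \eqref{f} below.

\begin{theorem}[Main Theorem]\label{main}
There is an isomorphism of $\KK[[Q]]$-algebras
$$\Theta:\big((H^*_\T(X)\otimes\KK)[[Q]],*\big)\longrightarrow\bigoplus_{\sigma\in X^\T}\KK[[Q]]$$
such that for all $\om$ and all admissible $\lambda$
$$\Theta(\hat s_\om(\lambda))=\big(f_\om(t_\sigma,\lambda)\big)_{\sigma\in X^\T}.$$
\end{theorem}

Here admissible means that $\lambda$ avoids the poles, see Section \ref{sec:wf}. For $r=1$ and $Q=0$ this is the theorem of \cite{RW} on weight functions. For $Q\neq0$ the function $f_\om$ stays the same, and only the points of evaluation move.

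The geometric content lies in the next statement. Let $\HQ_d$ be the hyperquot scheme of flags of subsheaves of $\OO_{\PP^1}^N$ of degree $d$. On $\HQ_d$ let $t$ denote the Chern roots of the universal subsheaves at a point of $\PP^1$.

\begin{theorem}\label{giambelli}
For $m\ge3$, admissible $\lambda_1,\dots,\lambda_m$ and every degree $d$
$$\la s_{\om_1}(\lambda_1),\dots,s_{\om_m}(\lambda_m)\ra_d=\int_{\HQ_d}\Ell(\HQ_d)\prod_{j=1}^mf_{\om_j}(t,\lambda_j).$$
Any of the Schubert varieties may be replaced by an opposite one.
\end{theorem}

\subsection{By-products}
We obtain the whole multiplication table. Let $f^\sigma$ be the weight function of the opposite Schubert variety.

\begin{corollary}\label{LR}
For admissible $\lambda,\lambda'$ and very general $\nu$
$$\hat s_\om(\lambda)*\hat s_{\om'}(\lambda')=\sum_{d,\sigma}Q^d\,c_{\om\om'}^{\sigma,d}\,\hat s_\sigma(\nu+d),$$
where
$$c_{\om\om'}^{\sigma,d}=\int_{\HQ_d}\Ell(\HQ_d)\,f_\om(t,\lambda)f_{\om'}(t,\lambda')f^\sigma(t,-\nu-d).$$
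This integral is the finite sum of residues \eqref{residue}.
\end{corollary}

We also obtain an elliptic Vafa-Intriligator formula: Theorem \ref{giambelli} and Proposition \ref{VI} express the generating series of all the invariants as a finite sum over the Bethe roots.

\subsection{Sources and scope}
Sections \ref{sec:orb} and \ref{sec:ring} are preparatory. The orbifold class is that of Borisov and Libgober \cite{BL2}, who treat quotients by finite groups. We adapt their argument to the stacks we need. Computing weight functions from a resolution inside a space of matrices follows \cite{FRW}. For $r=1$ the canonical class of $\HQ_d$ was found in \cite{GL}, and the discrepancies of unmarked bubbles in \cite{BF}. Lagrange inversion was applied to hyperquot schemes in \cite{OSX}.

The steps are assumed equal so that our birational maps are crepant. This is the zero weight condition of the elliptic Bethe ansatz. We make no claim for other flag varieties, and we do not compare our ring with the one announced in \cite{CSZ}.

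\subsection{Conventions}
Cohomology is $\T$-equivariant, has complex coefficients, and is completed with respect to the grading. Canonical classes are computed nonequivariantly. We write $\gamma=\sum\gamma_k\alpha_k$, where $\alpha_k$ are the simple roots and $\gamma_k$ is the degree of $\ell_k=c_1(\cS_k^*)$. For $\lambda\in\C^n$ we put $\ell_\lambda=\sum(\lambda,\alpha_k)\ell_k$. The weight $\rho$ satisfies $(\rho,\gamma)=|\gamma|=\sum\gamma_k$.

\section{The elliptic class of an orbifold pair}\label{sec:orb}

\subsection{Theta functions}
We use additive variables. Let $\theta$ be the odd theta function of \cite{RW}, with zeros on $\Lambda=2\pi i(\Z+\tau\Z)$. Fix $h\in\C$ such that no nonzero rational multiple of $h$ lies in $\Lambda$. For $\kappa\in(\QQ/\Z)^2$ put
$$\delta(x,b)=\frac{\theta'(0)\theta(x+b)}{\theta(x)\theta(b)},\qquad
\delta_\kappa(x,b)=e^{\kappa_2b}\,\delta\big(x+2\pi i(\kappa_1+\kappa_2\tau),b\big).$$
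The function $\delta$ is $2\pi i$-periodic in $x$, and $\delta(x+2\pi i\tau,b)=e^{-b}\delta(x,b)$. Hence $\delta_\kappa$ is well defined. In the variable $b$ it has simple poles on $\Lambda$, with residue $1$ at $b=0$, and
\begin{equation}\label{period}
\delta_\kappa(x,b+2\pi i)=e^{2\pi i\kappa_2}\delta_\kappa(x,b),\qquad
\delta_\kappa(x,b+2\pi i\tau)=e^{-x-2\pi i\kappa_1}\delta_\kappa(x,b).
\end{equation}
For $k\geq1$ we also have
\begin{equation}\label{distr}
\frac1k\sum_{k\kappa'=\kappa}\delta_{\kappa'}(x/k,kb)=\delta_\kappa(x,b),
\end{equation}
since both sides have the same multipliers, poles and residues in $x$.

\subsection{The class $\Ell(M,\Delta)$}
An {\em orbifold pair} consists of a smooth proper Deligne-Mumford stack $M$ with a $\T$-action and an invariant divisor $\Delta=\sum(1-a_i)D_i$. Here the $D_i$ are reduced, have no common components, and their union has normal crossings. We call $a_i$ the {\em weight} of $D_i$ and require $a_ih\notin\Lambda$. A divisor $D_i$ may cross itself if $a_i$ is rational. Let $\NN_i$ be the normal line bundle of the normalization of $D_i$, pushed forward to $M$. If $D_i$ is smooth, then $\NN_i=\OO(D_i)-\OO$ in K theory.

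Let $I^2M$ be the smooth stack of triples $(p,g_1,g_2)$, where $g_1,g_2$ are commuting automorphisms of $p\in M$. Its components are called sectors. On a sector a bundle from $M$ splits into eigenbundles. For a line bundle $L$ with $c_1(L)=x$, on which $g_j$ acts by $e^{2\pi i\kappa_j}$, set
$$R(L,b)=\begin{cases}x\,\delta(x,b)&\text{if }\kappa=0,\\ \delta_\kappa(x,b)&\text{if }\kappa\ne0.\end{cases}$$
We extend $R$ multiplicatively. Note that $R(\OO,b)=1$.

\begin{definition}
The class $\Ell(M,\Delta)\in H^*_\T(M)$ is the push-forward from $I^2M$ of
$$R(TM,h)\prod_i\frac{R(\NN_i,a_ih)}{R(\NN_i,h)} .$$
\end{definition}

Divisors of weight $1$ can be added or omitted freely. For a variety with a simple normal crossing divisor we get the class of \cite{BL1}, normalized as in \cite{RW}.

\begin{lemma}\label{res}
Suppose that $D_1,\dots,D_k$ are smooth.
\begin{enumerate}
\item As a function of $b=a_1h$, the class $\Ell(M,\Delta)$ has at most simple poles, located on $\Lambda$. Its residue at $0$ is the push-forward of the class of $D_1$, with the boundary cut out by the other divisors.
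\item If $\sum_{i\le k}m_iD_i$ is the divisor of an invariant rational function, then the class with weights $a_i+m_iv/h$ is an elliptic function of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\OO(D_1)$. If $\kappa=0$ on a sector, the residue of $R(L,b)$ is $c_1(L)$, which is the class of the part of $I^2D_1$ in that sector. If $\kappa\ne0$, the residue is $1$ and the sector lies in $I^2D_1$. Since $TD_1=TM-L$, we obtain (1). In (2) the multipliers \eqref{period} cancel, because $\OO(\sum m_iD_i)$ is equivariantly trivial.
\end{proof}

\subsection{Birational invariance}
Suppose that two pairs contain a common dense open subvariety on which their boundaries agree. They are {\em crepant equivalent} if the identification of $K+\Delta$ over this set extends to an isomorphism of the pull-backs to a common equivariant resolution $W$.

\begin{proposition}\label{crepant}
Let $(M_1,\Delta_1)$ and $(M_2,\Delta_2)$ be crepant equivalent, with positive rational weights. If $A_i\in H^*_\T(M_i)$ have the same pull-back to $W$, then
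$$\int_{M_1}\Ell(M_1,\Delta_1)A_1=\int_{M_2}\Ell(M_2,\Delta_2)A_2.$$
\end{proposition}

\begin{proof}
We first show that the class is preserved by push-forward along two kinds of crepant morphisms $\tilde M\to M$. In both cases the integrand on $I^2\tilde M$ is the pull-back of the integrand on $I^2M$ times a factor $\Phi$. We check that $\Phi$ pushes forward to $1$ on each sector $F$ of $M$.

\smallskip
{\em Roots.} Let $E$ be the $k$-th root of a smooth boundary divisor $D$ of weight $a$. Then $E$ has weight $ka$, and $\Phi=R(\OO(E),kah)/R(\OO(D),ah)$. Let $\kappa$ be the character of $\OO(D)$ on $F$. The preimage of $F$ has one piece for each $\kappa'$ with $k\kappa'=\kappa$. For $\kappa'=0$ it is the root stack of $F$, and otherwise it is a $\mu_k$-gerbe over $F\cap D$. So the claim is \eqref{distr}.

\smallskip
{\em Blow-ups.} Let $Z$ be a smooth connected center having normal crossings with the boundary, and let $j:E\to\tilde M$ be the exceptional divisor. In K theory the normal bundle of $Z$ is $\mathcal V=\mathcal V_0+\sum\mathcal V_i$, where $\mathcal V_i$ consists of the normal lines of the branches of $D_i$ containing $Z$. Put $a_0=1$. The weight of $E$ is $a_E=\sum_{i\ge0}a_i\operatorname{rank}\mathcal V_i$. We have $T\tilde M=TM+\NN_E-j_*\mathcal V$ and $\tilde\NN_i=\NN_i-j_*\mathcal V_i$. Hence
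$$\Phi=R(\NN_E,a_Eh)\Big/\prod_{i\ge0}R(j_*\mathcal V_i,a_ih).$$
On $Z_F=F\cap I^2Z$ split $\mathcal V$ into lines $L_l$ with roots $x_l$, characters $\kappa_l$ and weights $a_l$. The function
$$\Psi(u)=\delta(-u,a_Eh)\prod_l\frac{\delta_{\kappa_l}(x_l+u,a_lh)}{R(L_l,a_lh)}$$
is elliptic, because $a_E=\sum a_l$. The preimage of $F$ consists of the blow-up of $F$ along $Z_F$ and the projectivized eigenbundles $\PP(\mathcal V^\kappa)$ with $\kappa\ne0$.

With $u=-c_1(\OO(E))$, push-forward along $\PP(\mathcal V^\kappa)\to Z_F$ is the sum of the residues at $u=-x_l$ after division by $\prod_{\kappa_l=\kappa}(u+x_l)$. For $\kappa\neq0$ we translate $u$ and find that $\PP(\mathcal V^\kappa)$ contributes the residues of $\Psi$ near $-2\pi i(\kappa_1+\kappa_2\tau)$. On the blow-up of $F$ we have $\Phi=1+j_*\big((\Phi|_E-1)/(-u)\big)$, the division being formal. So it contributes $1$ plus the residues of $\Psi$ near $0$. This remains true when $Z_F=F$: then the blow-up is empty and $\Res_0\Psi=-1$. The residues of $\Psi$ add up to zero, which proves the claim.

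\smallskip
Now blow up strata to make the boundary simple. By \cite[Theorem B]{BR}, further blow-ups and roots lead to an iterated root stack over a smooth space with simple normal crossing boundary. The construction is functorial, hence equivariant. Therefore $\Ell(M,\Delta)$ pushes forward to the Borisov-Libgober class of the coarse space, taken with its crepant boundary. That class can be computed on any log resolution \cite{BL1, Wae}. (The proof uses weak factorization, which holds equivariantly for proper algebraic spaces \cite[Theorem 0.3.1]{AKMW}.) A stack and its coarse space have the same cohomology, so the projection formula completes the proof.
\end{proof}

\section{Stable maps and the quantum product}\label{sec:ring}

\subsection{The invariants}
The stack $\overline M_{0,m}(X,d)$ is smooth and its boundary has normal crossings \cite{FP}. For $m\ge3$ fix distinct points $p_1,\dots,p_m\in\PP^1$, and let $M_d$ be the corresponding fiber over $\overline M_{0,m}$. A curve in $M_d$ has a distinguished component $\PP^1$. Each node cuts off a {\em tail}, which contains at most one marked point. Let $D_{j,\gamma}$ be the divisor of curves having a tail of degree $\gamma$ with the $j$-th marked point. It is smooth, since by stability such a tail is unique. Let $D_{\emptyset,\gamma}$ be the divisor of unmarked tails of degree $\gamma$.

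A {\em frame} is a function $\varphi$ on nonzero effective degrees with $h\varphi(\gamma)\notin\Lambda$. An {\em insertion} $A^\varphi$ is a class $A\in H^*_\T(X)$ together with a frame. Define
$$\la A_1^{\varphi_1},\dots,A_m^{\varphi_m}\ra_d=\int_{M_d}\Ell(M_d,\Delta)\prod_j\ev_j^*A_j,$$
where $D_{j,\gamma}$ has weight $\varphi_j(\gamma)$ and $D_{\emptyset,\gamma}$ has weight $\varphi_{r\rho}(\gamma)-1\geq1$. By deformation invariance the result does not depend on the points $p_j$. We put $\la\dots\ra=\sum_dQ^d\la\dots\ra_d$.

\subsection{Gluing}
Let $\{e_k\}$ and $\{e^k\}$ be dual bases for the pairing $\int_X\Ell(X)AA'$. Let $\psi$ be a function on effective degrees such that the numbers $h\psi(\gamma)$ are distinct modulo $\Lambda$. Put $\psi^\pm_\gamma(\gamma')=\psi(\gamma\pm\gamma')-\psi(\gamma)$. The function $\psi_\gamma^-$ is only needed for $\gamma'\le\gamma$.

\begin{proposition}\label{glue}
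Divide $m$ insertions into two groups $A_S$ and $A_{S'}$, each with at least two members. Then
$$\la A_S,A_{S'}\ra_d=\sum_{\gamma,k}\big\la A_S,(e^k)^{\psi_\gamma^-}\big\ra_\gamma\,\big\la (e_k)^{\psi_\gamma^+},A_{S'}\big\ra_{d-\gamma}.$$
\end{proposition}

\begin{proof}
Take general $p_j\in\C$ and multiply those with $j\in S$ by a parameter $y$. This gives a map $\PP^1\to\overline M_{0,m}$ which meets the boundary transversally at smooth points. So the pull-back $M$ of $\overline M_{0,m}(X,d)$ is smooth. Its fiber over $y=1$ is $M_d$. Its fiber over $y=0$ is a reduced normal crossing divisor $\sum_\gamma B_\gamma$. Here $B_\gamma\simeq M_\gamma\times_XM_{d-\gamma}$, and the two factors carry the points of $S$ and $S'$ respectively.

Give the tails with at most one marked point their previous weights. Give $B_\gamma$ the weight $\psi(\gamma)+v/h$, and give $M_d$ the weight $(c-v)/h$ with $c$ general. By Lemma \ref{res}, applied to the function $y/(y-1)$, the integral over $M$ is an elliptic function of $v$. Its poles are simple and lie at $v=c$ and $v=-h\psi(\gamma)$.

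The residue at $v=c$ is $-\la A_S,A_{S'}\ra_d$. The residue at $v=-h\psi(\gamma)$ is an integral over $B_\gamma$. On $B_\gamma$ the divisor $B_{\gamma-\gamma'}$ cuts out the curves with a tail of degree $\gamma'$ at the gluing point of the first factor. Its weight has become $\psi^-_\gamma(\gamma')$. Likewise $B_{\gamma+\gamma'}$ gives a tail in the second factor, of weight $\psi^+_\gamma(\gamma')$. The other tails keep their weights. Since $TB_\gamma=TM_\gamma+TM_{d-\gamma}-TX$, the class of $B_\gamma$ is the product of the classes of the factors divided by $\Ell(X)$. The diagonal of $X$ has class $\sum e^k\otimes\Ell(X)e_k$. Hence this residue is the $\gamma$-term of the formula. The sum of all residues is zero.
\end{proof}

\subsection{The product}
Fix a very general linear function $\mu$ on $H_2(X)$. Elements of $H^*_\T(X)[[Q]]$ written without a frame are inserted with the frame $\mu$. For $m\geq2$ insertions define
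$$[A_1,\dots,A_m]=\sum_k\la A_1,\dots,A_m,(e^k)^{-\mu}\ra\,e_k,\qquad x*y=[x,y].$$
Take $\psi=\mu$ in Proposition \ref{glue}. It says that a group of at least two insertions may be replaced by its bracket. This applies inside $\la\dots\ra$ if at least two other insertions are present, and inside $[\dots]$ if at least one is.

In particular $(x*y)*w=[x,y,w]=x*(y*w)$. The product is commutative, and modulo $Q$ it is the cup product. So multiplication by $1$ is bijective, and the solution $\one$ of $1*\one=1$ is a unit. For an insertion $A$ and an element $x$ put
$$\hat A=[A,\one],\qquad \tr x=\la x,\one,\one\ra.$$

\begin{corollary}\label{trace}
We have $[A_1,\dots,A_m]=\hat A_1*\dots*\hat A_m$. For $m\ge4$ also
$$\la A_1,\dots,A_m\ra=\tr(\hat A_1*\dots*\hat A_m).$$
\end{corollary}

\begin{proof}
Adding $\one$ to a bracket does not change it, since $[A_1,\dots,A_m,\one]=[A_1,\dots,A_m]*\one$. Add $m$ copies and group one with each $A_j$ to get the first claim. For the second,
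\begin{align*}
\la A_1,\dots,A_m\ra&=\la[A_1,A_2,\one,\one],A_3,\dots,A_m\ra\\
&=\la A_1,\dots,A_m,\one,\one\ra=\tr[A_1,\dots,A_m].\qedhere
\end{align*}
\end{proof}

\begin{remark}\rm
Let $\tau\to i\infty$, and then let the real parts of $h$ and $b$ tend to $+\infty$. Then $\delta(x,b)/\delta(x,h)\to1$ and $\delta(x,-b)/\delta(x,h)\to e^{-x}$. So the frames $\pm\mu$ play the role of the twist by $\OO(-D)$ at the outgoing point, which appears in the quantum K theory product \cite{BM}.
\end{remark}

\section{A resolution of Schubert varieties and weight functions}\label{sec:wf}

The variety $X$ is the open set of injective maps in the stack
$$\XX=\Big[\bigoplus_{k<n}\Hom(\C^{kr},\C^{(k+1)r})\Big/\prod_{k<n}\GL_{kr}\Big].$$
The variables $t^{(k)}_a$ are the Chern roots of the tautological bundles $\cS_k$, and
$$T\XX=\sum_{k<n}\big(\Hom(\cS_k,\cS_{k+1})-\End\cS_k\big).$$
In $ch_2(T\XX)$ the class $ch_2(\cS_k)$ occurs with the coefficient $(k-1)r+(k+1)r-2kr=0$. Hence, nonequivariantly,
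\begin{equation}\label{ch}
c_1(T\XX)=2\ell_{r\rho},\qquad ch_2(T\XX)=\sum_k\ell_k^2-\sum_k\ell_k\ell_{k+1}.
\end{equation}

A fixed point $\om$ is an ordered partition $(J_1,\dots,J_n)$ of $\{1,\dots,N\}$ into blocks of size $r$. Put $I_k=J_1\cup\dots\cup J_k$. We label the basis of $\C^{kr}$ and the variables $t^{(k)}$ by $I_k$. Let $p_l(i)$ be the number of elements of $J_l$ smaller than $i$. For $i\in J_j$ and $j\le k<n$ set
$$b_{k,i}=1+p_j(i)-p_{k+1}(i)+\lambda_j-\lambda_{k+1}.$$
We call $\lambda\in\C^n$ {\em admissible} if $\varphi_\lambda$ is a frame and $hb_{k,i}\notin\Lambda$ for all $\om,k,i$. Define
\begin{equation}\label{f}
f_\om(t,\lambda)=\Sym\prod_{k<n}\prod_{i\in I_k}
\frac{\delta(t^{(k+1)}_i-t^{(k)}_i,\,b_{k,i}h)\prod_{i'\in I_k,\,i'>i}\delta(t^{(k)}_{i'}-t^{(k)}_i,h)}
{\prod_{i'\in I_{k+1},\,i'\ge i}\delta(t^{(k+1)}_{i'}-t^{(k)}_i,h)},
\end{equation}
where $\Sym$ is the sum over the permutations of each group $t^{(k)}$, $k<n$. For $r=1$ this is the weight function ${\bf w}_\om$ of \cite{RW}, up to a factor independent of $\om$ and $\lambda$. In general it is the weight function of \cite{RTV} up to normalization.

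Let $V_\om$ be the space of tuples of matrices whose $(i',i)$ entries vanish for $i'>i$. It is preserved by the upper triangular subgroup $B\subset\prod\GL_{kr}$. So we have a proper morphism
$$\pi:Z_\om=[V_\om/B]\longrightarrow\XX .$$
Each $(i,i)$ entry defines a divisor on $Z_\om$. We give the one in the $k$-th matrix the weight $b_{k,i}$, and call the resulting boundary $\Delta_\lambda$.

\begin{proposition}\label{Z}
\begin{enumerate}
\item We have $K_{Z_\om}+\Delta_\lambda=\pi^*(K_\XX+\ell_{r\rho-\lambda})$.
\item Let $(M,\Delta)$ be an orbifold pair. Let $\ev:M\to\XX$ be equivariant, smooth on every boundary stratum, and trivial on automorphism groups. Then $(M\times_\XX Z_\om,\Delta+\Delta_\lambda)$ is an orbifold pair, and its class pushes forward to $\Ell(M,\Delta)\,\ev^*f_\om(t,\lambda)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The class $-(K_{Z_\om}+\Delta_\lambda)$ is the sum of the characters of $V_\om$, each multiplied by its weight, plus $\sum_k\sum_{i<i'}(t^{(k)}_{i'}-t^{(k)}_i)$. Let $i\in J_j$ be the $a$-th element of $I_k$, and put $b_{j-1,i}=1$. The variable $t^{(k)}_i$ gets three contributions:
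\begin{itemize}
\item $2a-kr-1$ from the last sum,
\item $-(a-1)-p_{k+1}(i)-b_{k,i}$ from the $k$-th matrix,
\item $kr-a-r+p_k(i)+b_{k-1,i}$ from the $(k-1)$-st matrix.
\end{itemize}
They add up to $-(r+\lambda_k-\lambda_{k+1})$. So $K_{Z_\om}+\Delta_\lambda=-\ell_{r\rho+\lambda}$, and (1) follows from \eqref{ch}.

(2) The stack $Z_\om$ lies in the bundle of full flags in all the $\cS_k$, $k<n$. It is the zero locus of a transversal section of a bundle with roots $t^{(k+1)}_{i'}-t^{(k)}_i$, $i'>i$. By the assumptions $I^2(M\times_\XX Z_\om)=I^2M\times_\XX Z_\om$, and $I^2M\to\XX$ is smooth. Each root $w$ of that bundle contributes $w/R(w,h)=1/\delta(w,h)$. Each divisor with class $w$ contributes $\delta(w,b_{k,i}h)/\delta(w,h)$. The flag bundle contributes the remaining factors and the symmetrization.
\end{proof}

Over $X$ the map $\pi$ is a resolution of the Schubert variety $X_\om$. Indeed, the complement of the boundary maps isomorphically onto the open cell, where the flags in the $\cS_k$ are induced from $\C^N$. By (1) this resolution is crepant over $(X_\om,\pi_*\Delta_\lambda)$. The divisor $\pi_*\Delta_\lambda$ is supported on $\partial X_\om$, and it is determined by the condition $K_{X_\om}+\pi_*\Delta_\lambda\sim-\ell_{r\rho+\lambda}$.

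Let $E(X_\om,\lambda)$ be the Borisov-Libgober class of this pair, continued meromorphically in $\lambda$. For $r=1$ it is the class of \cite{RW}. For partial flags see \cite{KRW}. By (2)
$$s_\om(\lambda)=f_\om(t,\lambda)|_X .$$

\begin{definition}
The class $s_\om(\lambda)$ is always inserted with the frame $\varphi_\lambda$ of \eqref{phi}. The quantum elliptic class of $X_\om$ is $\hat s_\om(\lambda)=[s_\om(\lambda)^{\varphi_\lambda},\one]$.
\end{definition}

Reversing the order of $\{1,\dots,N\}$ we get $f^\om$ and $s^\om$ for the opposite Schubert varieties. Everything below applies to them without change.

\section{Canonical divisors of the spaces of rational curves}

\subsection{From stable maps to the hyperquot scheme}
Fix $d$ and $p_1,\dots,p_m$, and put $M^0=M_d$. For $1\le k\le m$ let $M^k$ parametrize the following data.
\begin{itemize}
\item A curve $C$ obtained from $\PP^1$ by attaching a possibly empty chain of rational curves at each $p_j$ with $j>k$. The marked point $x_j$ lies on the last component of the chain. If there is no chain, $x_j=p_j$.
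\item A map $C\to\XX$ of degree $d$, with nonzero degree on each component of a chain. It lands in $X$ outside finitely many {\em base points}, which avoid the nodes and the points $x_j$ with $j>k$.
\end{itemize}
This is a fiber of the quasimap graph space of \cite[\S7.2]{CKM} over $(\PP^1)^{m-k}$. So it is a proper Deligne-Mumford stack. We have $M^m=\HQ_d$. Each $M^k$ contains the variety $U$ of maps $\PP^1\to X$ of degree $d$, and has evaluation maps $\ev_j:M^k\to\XX$ at all the points $x_j$.

\begin{lemma}\label{smooth}
The stack $M^k$ is smooth, the singular curves form a normal crossing divisor, and $U$ is dense. Each $\ev_j$ satisfies the assumptions of Proposition \ref{Z}(2).
\end{lemma}

\begin{proof}
The pull-back to $C$ of the tangent complex of $\XX$ is a sheaf $\mathcal F$, because $\bigoplus\End\cS_l\to\bigoplus\Hom(\cS_l,\cS_{l+1})$ is generically injective. Since $X$ is homogeneous, the map $\mathfrak{gl}_N\otimes\OO_C\to\mathcal F$ has a cokernel of finite length. For a smooth point $x$ we have $H^1(\OO_C(-x))=0$, hence $H^1(\mathcal F(-x))=0$. So for each single $j$ the map from $M^k$ to the product of $\XX$ and the stack of curves is smooth.

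The complement of $X$ in $\XX$ has codimension at least two. By the same vanishing a general point of $\HQ_d$ therefore has no base points, and $U$ is dense. Finally, an automorphism acts trivially on $\cS_l$ at $x_j$. Indeed, either $\cS_l|_{x_j}\subset\C^N$, or $x_j$ lies on the distinguished component, where $\cS_l$ is a subsheaf of $\OO^N$.
\end{proof}

The product of several evaluation maps need not be smooth. For this reason we pass from $M^0$ to $M^m$ one point at a time.

\subsection{The canonical divisor}
Let $\varpi:\mathcal C\to M^k$ be the universal curve and $c:\mathcal C\to\PP^1$ the contraction. For a boundary divisor $D$ let $\gamma(D)$ be the degree of its tail, and let $E_D\subset\mathcal C$ be the divisor swept out by these tails. The line bundle $\det\cS_l^*(\sum_D\gamma_l(D)E_D)$ has degree zero on every component of a tail. Hence
\begin{equation}\label{L}
\ell_l+\sum_D\gamma_l(D)E_D=\varpi^*L_l+d_l\,\eta,\qquad\eta=c^*[pt],
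\end{equation}
for a line bundle $L_l$ on $M^k$. The Pl\"ucker coordinates give the usual morphism
$$M^k\longrightarrow\Pi=\prod_l\PP\big({\textstyle\bigwedge^{lr}}\C^N\otimes H^0(\OO_{\PP^1}(d_l))\big).$$
On $U$ it is an embedding which does not depend on $k$, and the $L_l$ are the pull-backs of the hyperplane bundles. Put $L_\lambda=\sum(\lambda,\alpha_l)L_l$. Restricting \eqref{L} to $x_j$ we get
\begin{equation}\label{Lev}
\sum_\gamma(\lambda,\gamma)D_{j,\gamma}=L_\lambda-\ev_j^*\ell_\lambda .
\end{equation}
This is an isomorphism whose restriction to $U$ does not depend on $k$.

Let $\Delta^k$ be the boundary on $M^k$ with weight $\varphi_{r\rho}(\gamma)$ on $D_{j,\gamma}$ and weight $\varphi_{r\rho}(\gamma)-1$ on $D_{\emptyset,\gamma}$. The latter divisors exist only for $k=0$.

\begin{theorem}\label{canonical}
We have $K_{M^k}+\Delta^k\sim_\QQ-L_{d+2r\rho}$, and the pairs $(M^k,\Delta^k)$ are crepant equivalent to each other.
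\end{theorem}

\begin{proof}
To compute a divisor class we may restrict to curves with at most one node. There the dualizing sheaf of $\varpi$ is $K_\varpi=-2\eta+\sum E_D$. We have $\varpi_*(E_D^2)=-D$, and the products of $E_D$ with $\eta$, with $\varpi^*L_l$ and with the other $E_{D'}$ push forward to zero. Put $x=\sum x_j$. In K theory
$$TM^k(-\log\textstyle\sum D)=R\varpi_*\mathcal F+R\varpi_*\big(c^*T\PP^1(-x)\big)-R\varpi_*\big(K_\varpi^{-1}(-x)\big).$$
By Grothendieck-Riemann-Roch, \eqref{ch} and \eqref{L},
\begin{align*}
c_1(R\varpi_*\mathcal F)&=\varpi_*\big(ch_2(\mathcal F)-\tfrac12c_1(\mathcal F)K_\varpi\big)\\
&=L_d-\sum_D\tfrac12(\gamma(D),\gamma(D))D+L_{2r\rho}-\sum_Dr|\gamma(D)|D .
\end{align*}
Without the twist by $-x$ the other two terms would contribute $-\varpi_*(K_\varpi^2)=\sum D$. The twist subtracts $\sum_jx_j^*(\sum E_D)=\sum D_{j,\gamma}$. Therefore
$$-K_{M^k}-\sum D=L_{d+2r\rho}-\sum_D\varphi_{r\rho}(\gamma(D))D+\sum_\gamma D_{\emptyset,\gamma},$$
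which is the first claim.

Let $\overline U$ be the normalization of the closure of $U$ in $\Pi$. A point of the closure outside $U$ consists of a map of degree $d-\gamma$, with $\gamma\ne0$, and divisors of degrees $\gamma_l$ on $\PP^1$. Such points have codimension at least $(2r-1)|\gamma|$. So they form a divisor only if $r=1$ and $\gamma=\alpha_l$.

Over a general point of such a divisor $M^k$ has exactly one point, and it has no automorphisms. For $k=0$ we attach the unique line of class $\alpha_l$. For $k>0$ we replace $\cS_l$ by its unique subsheaf of colength one at the given point that contains $\cS_{l-1}$. Also $\varphi_\rho(\alpha_l)-1=1$. Thus, outside a set of codimension two in $\overline U$, the map $M^k\to\overline U$ is an isomorphism and $\Delta^k$ vanishes.

On a common resolution the difference of two divisors $K_{M^k}+\Delta^k$ is now exceptional over $\overline U$. It is numerically trivial by the first claim. By the negativity lemma it is zero.
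\end{proof}

\subsection{Proof of Theorem \ref{giambelli}}
Both sides are meromorphic in the $\lambda_j$. So we may assume that each $\lambda_j$ is rational and $(\lambda_j,\alpha_l)\ge r$ for all $l$. Then all weights are positive rational numbers. Put $\xi_j=r\rho-\lambda_j$ and $f_j=f_{\om_j}(t,\lambda_j)$. The boundary
$$\tilde\Delta^k=\Delta^k+\sum_{j,\gamma}(\xi_j,\gamma)D_{j,\gamma}$$
has weight $\varphi_{\lambda_j}(\gamma)$ on $D_{j,\gamma}$. Let
$$\mathcal I_k=\int_{M^k}\Ell(M^k,\tilde\Delta^k)\prod_j\ev_j^*f_j .$$
The theorem says that $\mathcal I_0=\mathcal I_m$. We show that $\mathcal I_{k-1}=\mathcal I_k$.

For $i\in\{k-1,k\}$ form $\mathcal Z^i=M^i\times_\XX Z_{\om_k}$ using $\ev_k$, with the boundary $\Gamma^i=\tilde\Delta^i+\Delta_{\lambda_k}$. By Proposition \ref{Z}(2) and Lemma \ref{smooth}
$$\mathcal I_i=\int_{\mathcal Z^i}\Ell(\mathcal Z^i,\Gamma^i)\prod_{j\ne k}\ev_j^*f_j .$$

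Both stacks contain $U\times_\XX Z_{\om_k}$ as a dense open subvariety. Indeed, the part lying over $X\subset\XX$ is dense, because $\mathcal Z^i\to Z_{\om_k}$ is smooth. Over $X$ the set $U$ is dense in each fiber of $\ev_k$, by $\GL_N$-equivariance. Let $W$ be a common resolution.

For $j\ne k$ the two maps $\ev_j:W\to\XX$ coincide. If $j>k$, they are maps to the variety $X$ which agree on a dense set. If $j<k$, then near $p_j$ we have two flags of subsheaves of $\OO^N$ with quotients flat over $W$. They agree over a dense open subset of $W$, hence everywhere. The two maps $W\to\Pi$ coincide as well.

By Proposition \ref{Z}(1) and \eqref{Lev}
$$K_{\mathcal Z^i}+\Gamma^i=(K_{M^i}+\Delta^i)+L_{\xi_k}+\sum_{j\ne k}\big(L_{\xi_j}-\ev_j^*\ell_{\xi_j}\big),$$
and over $U$ this isomorphism is the same for both values of $i$. The term $\ev_k^*\ell_{\xi_k}$, which does depend on $i$, has canceled. This is the reason for the choice \eqref{phi}. Each remaining term has the same pull-back to $W$ for both values of $i$, compatibly with the identification over $U$. For the first term this is Theorem \ref{canonical}, and for the others it was just shown.

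So the two pairs are crepant equivalent, and Proposition \ref{crepant} gives $\mathcal I_{k-1}=\mathcal I_k$. \qed

\section{Weight functions are representatives of quantum elliptic classes}

\subsection{Calculation via torus fixed points}
A $\T$-fixed point of $\HQ_d$ has the form $\cS_k=\bigoplus_{i\in I_k}\OO(-d_{k,i})$, where the sets $I_k$ belong to some $\sigma\in X^\T$. Here $d_{n,i}=0$, $\sum_id_{k,i}=d_k$, and $m_{k,i}=d_{k,i}-d_{k+1,i}\ge0$. The fixed component is $\prod\PP^{m_{k,i}}$, and its hyperplane classes are
$$u_{k,i}=t^{(k+1)}_i-t^{(k)}_i .$$
A Chern root of $T\XX$ which has degree $e$ along $\PP^1$ occurs $e+1$ times in the tangent bundle of $\HQ_d$. Put
$$\Omega=\prod_{k<n}\frac{\prod_{i,i'}\delta(t^{(k+1)}_{i'}-t^{(k)}_i,h)}{\prod_{i\ne i'}\delta(t^{(k)}_{i'}-t^{(k)}_i,h)} .$$
Note that $\delta(x,h)/\delta(-x,h)=\theta(x+h)/\theta(x-h)$. So for $f\in H^*_\T(\XX)$ the localization theorem gives
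\begin{equation}\label{residue}
Q^d\int_{\HQ_d}\Ell(\HQ_d)f=\sum_\sigma\sum_{(d_{k,i})}\Res_{u=0}\;f\,\Omega\prod_{k,i}Y_{k,i}^{d_{k,i}}\;du,
\end{equation}
with $Y_{k,i}$ as in \eqref{bethe}.

\begin{proposition}\label{VI}
For each $\sigma$ the Bethe equations have a unique solution $t_\sigma$ over $\KK[[Q]]$ with $t^{(k)}_i\equiv z_i$ modulo $Q$ for $i\in I_k$. There are invertible series $c_\sigma\in\KK[[Q]]$ such that for all $f$
$$\sum_dQ^d\int_{\HQ_d}\Ell(\HQ_d)f=\sum_\sigma c_\sigma f(t_\sigma).$$
\end{proposition}

\begin{proof}
Fix $\sigma$ and let $i\in J_j$. Up to a unit of $\KK[[u]]$, the function $Y_{k,i}$ equals $Q_ku_{k-1,i}/u_{k,i}$, where $u_{j-1,i}$ means $1$. Hence
$$Y_{j,i}Y_{j+1,i}\cdots Y_{k,i}=G_{k,i}/u_{k,i},\qquad G_{k,i}\in Q_j\cdots Q_k\cdot\KK[[u]]^\times .$$
The Bethe equations become $u=G(u)$. This system has a unique solution $u^*\equiv0$ modulo $Q$, and its coordinates are nonzero.

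Further, $\prod Y_{k,i}^{d_{k,i}}=\prod(G_{k,i}/u_{k,i})^{m_{k,i}}$, and $\Omega_0=\Omega\prod u_{k,i}$ is a unit. By multivariate Lagrange inversion \cite{Go} the $\sigma$-terms of \eqref{residue}, summed over all $d$, give
$$\sum_{m\ge0}[u^m]\big(f\,\Omega_0\,G^m\big)=\frac{f\,\Omega_0}{\det(1-\partial G/\partial u)}\Big|_{u=u^*}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal B=\bigoplus_\sigma\KK[[Q]]$, with the nondegenerate trace $\tr_{\mathcal B}(x)=\sum c_\sigma x_\sigma$. Fix an admissible $\lambda^0$. The matrix of fixed point restrictions of the classes $s_\om(\lambda^0)$ is triangular with nonzero diagonal. So the $\hat s_\om(\lambda^0)$ form a basis, and
$$\Theta(\hat s_\om(\lambda^0))=\big(f_\om(t_\sigma,\lambda^0)\big)_\sigma$$
defines a linear isomorphism. Modulo $Q$ it is the restriction to the fixed points, hence $\epsilon=\Theta(\one)$ is invertible. Corollary \ref{trace}, Theorem \ref{giambelli} and Proposition \ref{VI} give
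$$\tr(x_1*\dots*x_m)=\tr_{\mathcal B}\big(\Theta(x_1)\cdots\Theta(x_m)\big)\qquad\text{for }m\ge4.$$

Apply this to $x,\one,\dots,\one$ with $m=4$ and with $m=5$. We get $\epsilon^3=\epsilon^4$, so $\epsilon=1$. Now compare $(x,y,w,\one)$ with $(x*y,w,\one,\one)$. We get $\Theta(x*y)=\Theta(x)\Theta(y)$.

Finally, let $\lambda$ be any admissible parameter. Use the same three results with one insertion $s_\om(\lambda)$ and three insertions from the basis. By linearity
$$\tr(\hat s_\om(\lambda)*x)=\sum_\sigma c_\sigma f_\om(t_\sigma,\lambda)\,\Theta(x)_\sigma$$
for all $x$. Hence $\Theta(\hat s_\om(\lambda))=(f_\om(t_\sigma,\lambda))_\sigma$. \qed

\medskip
In particular the ring with its classes $\hat s_\om(\lambda)$ does not depend, up to isomorphism, on the auxiliary function $\mu$.

\subsection{Proof of Corollary \ref{LR}}
We use the classical orthogonality relations \cite{RTV}, which for blocks of equal size read
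$$\int_X\Ell(X)\,s_\om(\lambda)\,s^\sigma(-\lambda)=\begin{cases}1&\text{if }\om=\sigma,\\0&\text{otherwise.}\end{cases}$$
The normalization is correct, since $X_\om$ and its opposite variety meet transversally at one point away from their boundaries.

For $\psi=\varphi_\nu$ we have $\psi^+_d=\varphi_{\nu+d}$ and $\psi^-_d=\varphi_{-\nu-d}$. Apply Proposition \ref{glue} to the first two entries of
$$\hat s_\om(\lambda)*\hat s_{\om'}(\lambda')=[s_\om(\lambda),s_{\om'}(\lambda'),\one].$$
In the term where these two entries carry the degree $d$, use the dual bases $s_\sigma(\nu+d)$ and $s^\sigma(-\nu-d)$. The result is
$$\sum_{d,\sigma}Q^d\,\la s_\om(\lambda),s_{\om'}(\lambda'),s^\sigma(-\nu-d)\ra_d\;\hat s_\sigma(\nu+d).$$
Theorem \ref{giambelli} evaluates the coefficients. \qed

\section{The example $X=\PP^1$}

Let $n=2$, $r=1$ and $l=\lambda_1-\lambda_2$. The Bethe equation is
$$Q\,\delta(z_1-t,h)\,\delta(z_2-t,h)=1 .$$
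At its roots the quantum classes take the following values.
$$\def\arraystretch{1.6}
\begin{array}{|c|c|}\hline
\text{Schubert variety}&\text{quantum elliptic class}\\ \hline\hline
\PP^1&\delta(z_2-t,lh)/\delta(z_2-t,h)\\ \hline
\text{the point}&Q\,\delta(z_1-t,(l+1)h)\\ \hline
\text{the opposite point}&Q\,\delta(z_2-t,(l+1)h)\\ \hline
\end{array}$$
For $l=1$ the first class is the unit. For $l=0$ the product of the last two is $Q$, as in the quantum cohomology of the line.

\end{document}
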